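\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Cyclic coverings with few branch points]{Monodromy of Cyclic Coverings of the Projective Line with Few Branch Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monodromy on the primitive homology of a cyclic covering of degree $d$ of the projective line is shown to be arithmetic whenever there are more than $d$ branch points, with no condition on the ramification. For infinitely many $d$, we show that $4d/5$ branch points suffice, and that $17d/30$ suffice for the Burau representation. This range includes cocompact lattices of higher rank, for which we prove two arithmeticity criteria that need no unipotent elements in the monodromy group.
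\end{abstract}

\maketitle

\section{Introduction}

A group of integral matrices is {\bf arithmetic} if it is of finite index among the integral points of its Zariski closure, and {\it thin} otherwise. Both kinds occur as monodromy groups. Deligne and Mostow \cite{DM} found thin ones among the families of smooth projective curves
\[X:\quad y^d=(x-a_1)^{k_1}\cdots(x-a_{n+1})^{k_{n+1}},\]
where $0<k_i<d$ and $\gcd(d,k_1,\dots,k_{n+1})=1$. As the $a_i$ move, the pure braid group $P_{n+1}$ acts on $H_1(X,\Z)$; call its image $\Gamma_X$. Venkataramana \cite{Ve1} proved that $\Gamma_X$ is arithmetic if all $k_i$ are prime to $d$ and $n\geq 2d$. He had treated equal exponents in \cite{Ve2}.

If $\infty$ is a branch point, we give it the exponent $-\sum k_i$ modulo $d$. We then have $N$ branch points and a tuple $k=(k_1,\dots,k_N)$ with sum divisible by $d$. Put $\zeta=e^{2\pi i/d}$ and $E=\Q(\zeta)$, and let $K$ be the maximal real subfield of $E$. The {\it primitive part} $V(k)$ of $H_1(X,\Q)$, on which the deck group acts by faithful characters, is a skew-hermitian space of dimension $N-2$ over $E$. Let $\Gamma(k)$ be the monodromy group on it. By saying that $\Gamma(k)$ is arithmetic we mean that it is commensurable with $SU(V(k))(O_K)$. The whole homology is the sum of the primitive parts of the quotient coverings of degree $e\mid d$, $e\geq2$. Let $N_e$ be the number of branch points of such a quotient.

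A {\it block} is a nonempty proper subset $I\subset\{1,\dots,N\}$ with $\sum_{i\in I}k_i\equiv0 \pmod d$. The complement of a block is a block, and blocks exist if $N>d$. The strongest earlier result known to us is that of Menet and Nguyen \cite{MN}. They prove that $\Gamma(k)$ is arithmetic if $N\geq5$, the real rank is at least two, and there are complementary blocks each of which either has two elements or has exponents generating $\Z/d\Z$. For exponents prime to $d$, this essentially gives the primitive part for $n\geq d$. The arguments of \cite{Ve1,Ve2,MN} all start from the unipotent elements that a block provides. They cannot pass the bound $d$: if $\sum k_i=d$, then $V(k)$ is anisotropic and there are no such elements.

We remove the conditions on the exponents, and we pass this bound for infinitely many $d$. Let $\cD$ be the set of integers
\[d=30\,p_1\cdots p_r\qquad(r\geq0,\quad p_i\in\Z,\quad 2\leq p_i\leq 5\,p_1\cdots p_{i-1}).\]
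It contains the numbers $30\cdot2^a3^b5^c$ and all factorials from $5!$ on.

\begin{theorem}\label{whole}
Suppose that all $k_i$ are prime to $d$. Then $\Gamma_X$ is arithmetic in each of the following cases:

{\rm[1]} $n\geq d$;

{\rm[2]} $d\in\cD$ and $n\geq 4d/5$;

{\rm[3]} $d\in\cD$, all $k_i$ are $1$, and $n\geq 17d/30$.

\noindent For arbitrary exponents, $\Gamma_X$ is arithmetic if $N_e>e$ for all divisors $e\geq2$ of $d$, and $N_e>2e$ for the proper divisors $e\in\{2,3,4,6\}$.
\end{theorem}

For the primitive part no condition on the exponents is needed.

\begin{theorem}\label{primitive}
The group $\Gamma(k)$ is arithmetic if $N>d$. If $d\in\cD$, it is arithmetic if $N\geq 4d/5$.
\end{theorem}

The first assertion follows from a more precise one. For a set $I$ of indices, put $E_I=\Q(\zeta^{k_i}:i\in I)$, and let $K_I$ be its maximal real subfield.

\begin{theorem}\label{blocks}
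Suppose that $N\geq5$ and that there is a block. Then $\Gamma(k)$ is arithmetic, except possibly when the indices are the disjoint union of two minimal blocks $I,J$ and either

{\rm(a)} $|I|=2$ and $K_I\not\subset K_J$, or

{\rm(b)} $E_I=\Q(\sqrt{-1})$ and $E_J=\Q(\sqrt{-3})$, so that $d=12$.
\end{theorem}

Thus, if $d\neq12$, it is enough to have one block with $3\leq|I|\leq N-3$. Exception (a) cannot be dropped. For $d=12$ it contains the thin examples $(5,7,4,4,4)$, $(5,7,3,3,6)$ and $(5,7,3,3,3,3)$ of \cite{DM}.

McMullen \cite{Mc} asked when the Burau representation of the braid group on $m$ strands at a primitive $d$-th root of unity has arithmetic image. This is the case $k_1=\dots=k_m=1$, $m=n+1$. Denote the group $\Gamma(k)$ by $\Gamma_{m,d}$.

\begin{theorem}\label{burau}
The group $\Gamma_{m,d}$ is arithmetic in the following cases:

{\rm[1]} $d\in\{8,9,10,12\}$ and $m$ is arbitrary;

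{\rm[2]} $d=14$ and $m\neq5$, or $d=18$ and $m\geq8$;

{\rm[3]} $d\in\cD$ and $m\geq 17d/30-1$.
\end{theorem}

For $m\leq d$ these lattices are cocompact. For example, $\Gamma_{5,12}$ gives a cocompact lattice in $SU(2,2)$. We know of no earlier case in which a group $\Gamma(k)$ was shown to be a cocompact lattice of higher rank.

\begin{remark}
These results fall short of a classification. We do not decide the families (a) and (b), nor most tuples without a block. In particular we prove nothing about $\Gamma_{m,d}$ for $d\geq7$ prime and $4\leq m\leq d$. We do not claim that $4/5$ and $17/30$ are optimal.
\end{remark}

\subsection{Description of the Proof}
A block gives unipotent elements, by the commutator construction of \cite{Ve1}; see also \cite{MN}. In general they are defined only over $E_I$ or $E_J$. We use them to generate an arithmetic group over one of these subfields. That group and the braid group provide two different rational structures at a second cusp, and together these fill the unipotent radical.

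Without a block, we start from an arithmetic lattice of Deligne and Mostow and enlarge it in two ways. Theorem \ref{step} raises the dimension by one. It answers a case of Nori's question on discrete groups containing a lattice of a subgroup, which is studied in \cite{CV}. Its proof applies Ratner's theorem to the stabiliser of a vector, as is done in work on the Oppenheim conjecture \cite{BP}. Theorem \ref{field} enlarges the field. Its proof combines Witt's theorem with strong approximation on a sphere, a method that goes back to Kneser \cite{Kn}.

\section{Algebraic Groups}

In this section $E$ is any CM field, $K$ is its maximal real subfield, and hermitian spaces are nondegenerate. Skew-hermitian forms become hermitian after scaling. The {\it index} of $V$ at a real place of $K$ is $\min(p,q)$, where $(p,q)$ is the signature there. The real rank of $SU(V)$ is the sum of the indices. For a $K$-group $G$ we write $G_v=G(K_v)$ and $G_\infty=\prod_{v\mid\infty}G_v$.

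We use freely the theorems of Witt and Landherr, Borel density, Godement's criterion and strong approximation \cite{PR}, as well as the normal subgroup and superrigidity theorems of Margulis \cite{Mar}. We also need the following three results.

\smallskip
(U) (\cite{Ra,Va,Ve3}; see \cite[\S2]{Ve1}.) Let $SU(V)$ have real rank at least two. Let $\xi\in V$ be isotropic, and let $N_\xi$ be the unipotent radical of the stabiliser of $E\xi$. Suppose that a subgroup of $U(V)(K)$ contains an arithmetic subgroup of $N_\xi$ and an element $g$ with $g\xi\not\perp\xi$. Then it contains an arithmetic subgroup of $SU(V)$.

(C) If $V$ has index at least two at some real place, then every arithmetic subgroup of $SU(V)$ contains a congruence subgroup. (Centrality of the congruence kernel is due to Rapinchuk and Tomanov, see \cite[Ch.~9]{PR}. The metaplectic kernel is trivial by \cite{PrR}.)

(W) (\cite{No,We}.) If $G$ is a simply connected semisimple $\Q$-group, then a finitely generated Zariski dense subgroup of $G(\Z)$ has open closure in $G(\widehat\Z)$.

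\subsection{An inductive step for anisotropic unitary groups}

\begin{lemma}\label{lie}
Let $Y$ be a complex hermitian space of dimension at least three, and let $y\in Y$ be non-isotropic. A proper real subalgebra $\mathfrak h$ of $\mathfrak{su}(Y)$ containing $\mathfrak{su}(y^\perp)$ preserves $\C y$, and its derived algebra is $\mathfrak{su}(y^\perp)$.
\end{lemma}

\begin{proof}
Put $F=y^\perp$. Then $\mathfrak{sl}(Y)=\mathfrak{sl}(F)\oplus\C\oplus F\oplus F^*$, and conjugation exchanges $F$ and $F^*$. The part of $\mathfrak h_\C$ in $F\oplus F^*$ is a proper $\mathfrak{sl}(F)$-submodule stable under conjugation. If it is not zero, then $\dim F=2$ and it is the graph of an isomorphism $F\to F^*$. The bracket of two basis vectors of this graph has a nonzero component in the summand $\C$. That summand then lies in $\mathfrak h_\C$, which is impossible because it does not preserve the graph.
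\end{proof}

\begin{lemma}\label{dense}
Let $H=SU(W)$ with $\dim W\geq3$, let $\Delta\subset H$ be arithmetic, and let $v_0$ be a real place. Let $L$ be either $H_{v_0}$, or the stabiliser in $H_{v_0}$ of a non-isotropic vector $w\in W_{v_0}$ that is not proportional to a vector of $W$. If $L$ is not compact, then $\Delta L$ is dense in $H_\infty$.
\end{lemma}

\begin{proof}
The first case follows from strong approximation. In the second, $L$ is generated by unipotent one-parameter groups. By Ratner's theorem \cite{Rat}, the closure of $\Delta L$ is $\Delta M$, for a closed subgroup $M\supset L$ in which $\Delta\cap M$ is a lattice. Let $\mathbf M$ be the Zariski closure of $\Delta\cap M$ in the $K$-group $H$. By the form of Borel density for unipotent subgroups, $\mathbf M_{v_0}\supset L$.

If $\mathbf M\neq H$, Lemma \ref{lie} shows that $\C w$ is the common kernel of the derived algebra of ${\rm Lie}\,\mathbf M$. This line is then defined over $E$, contrary to hypothesis. So $\mathbf M=H$. The nonzero algebra ${\rm Lie}\,M\cap{\rm Lie}\,H_{v_0}$ is normalised by $\Delta\cap M$, and is therefore an ideal of ${\rm Lie}\,H_{v_0}$. Hence $M\supset H_{v_0}$, and we are in the first case.
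\end{proof}

\begin{theorem}\label{step}
Let $V$ be an anisotropic hermitian space with index at least two at a real place $v_0$, and let $0\neq a\in V$. Let $\Gamma\subset U(V)(O_K)$ contain an arithmetic subgroup of $SU(a^\perp)$, and suppose that $\Gamma$ does not preserve $Ea$. Then $\Gamma$ contains an arithmetic subgroup of $G=SU(V)$.
\end{theorem}

\begin{proof}
For $b\in\Gamma a$, the group $\Gamma$ contains an arithmetic subgroup of $H^b=SU(b^\perp)$. It is Zariski dense in $H^b$, since $H^b_{v_0}$ is not compact. By Lemma \ref{lie}, $\Gamma\cap G$ is Zariski dense in $G$; we replace $\Gamma$ by this group. It suffices to prove that $G_\infty/\Gamma$ is compact. By anisotropy, $H^a_\infty=\Omega(\Gamma\cap H^a)$ for a compact set $\Omega$.

At each real place $v$, split $V_v$ into orthogonal positive and negative definite parts, one of which contains $a$. This gives a Euclidean norm on $V_\infty=\bigoplus V_v$ and a maximal compact subgroup $C\subset G_\infty$ preserving it. Put
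\[m(g)=\min_{b\in\Gamma a}\|gb\|\qquad(g\in G_\infty).\]
If $m$ is bounded, then $G_\infty=\Omega_1H^a_\infty\Gamma=\Omega_1\Omega\Gamma$ with $\Omega_1$ compact, and we are done. So suppose that $m(g_j)\to\infty$. After multiplying on the right by elements of $\Gamma$, we may assume that $m(g_j)=\|g_ja\|$.

At each indefinite place choose $a'_v$ in the other definite part, with $(a'_v,a'_v)=-(a,a)$. Let $\alpha_v(r)$ multiply $a\pm a'_v$ by $e^{\pm r}$ and fix the orthogonal complement of these two vectors. Every vector of $V_\infty$ of the same hermitian length as $a$ is moved by $C$ to a vector $\alpha(r)a$, where $\alpha(r)=\prod\alpha_v(r_v)$ and $r_v\geq0$. So we may also assume that $g_j=\alpha(r_j)\omega_j$ with $\omega_j\in\Omega$. Put $\rho_j=\max_v e^{r_{j,v}}$, which tends to infinity. Pass to a subsequence along which $\omega_j\to\omega$ and the ratios $e^{r_{j,v}}/\rho_j$ converge. Then, for all $x\in V$,
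\[\rho_j^{-2}\|g_jx\|^2\longrightarrow\sum_v|(x,\ell_v)|^2,\]
where $\ell_v$ is a multiple of the isotropic vector $\omega_v^{-1}(a-a'_v)$, or zero at a definite place. Not all $\ell_v$ vanish, and $(a,\ell_v)\neq0$ whenever $\ell_v\neq0$. Since $\|g_jb\|\geq\|g_ja\|$ for $b\in\Gamma a$, we conclude:
\begin{equation}\label{minimum}
\ell=(\ell_v)\text{ minimises }\ \ell'\mapsto\sum_v|(a,\ell'_v)|^2\ \text{ on the closure of }\Gamma\ell.
\end{equation}

Choose $v$ with $\ell_v\neq0$, taking $v=v_0$ if possible. As $V$ is anisotropic, $\ell_v$ is not proportional to a vector of $V$. Hence there is at most one $E$-plane $\Pi\subset V$ with $\ell_v\in\Pi_v$. By Zariski density there is $b\in\Gamma a$ with
\[(b,\ell_v)\neq0,\qquad b\notin\C a+\C\ell_v,\qquad b\notin\Pi.\]
The projection $w$ of $\ell_v$ to $b^\perp$ is non-isotropic, and is not proportional to a vector of $V$. Let $L$ be the stabiliser of $\ell_{v_0}$ in $H^b_{v_0}$. If $\ell_{v_0}=0$, it is $H^b_{v_0}$. Otherwise it is the special unitary group of the complement of the hyperbolic plane $\C b+\C\ell_{v_0}$. In both cases $L$ is not compact, because the index is at least two. By Lemma \ref{dense}, the closure of $\Gamma\ell$ contains $H^b_v\ell$.

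The tangent space to $H^b_v\ell_v$ at $\ell_v$ contains the complex subspace $\{b,\ell_v\}^\perp$. This is not orthogonal to $a$, since $a\notin\C b+\C\ell_v$. So $h\mapsto(a,h\ell_v)$ is a submersion $H^b_v\to\C$ at $h=1$. We can therefore decrease $|(a,\ell_v)|$ without changing the other components of $\ell$. This contradicts \eqref{minimum}.
\end{proof}

\subsection{Extension of the field}

\begin{theorem}\label{field}
Let $E_0\subset E$ be CM fields with $r=[E:E_0]\geq2$ and $E=E_0(\theta)$, where $\theta$ is a root of unity. Let $Y_0=W\perp E_0s$ be a hermitian space over $E_0$. Suppose that $W$ has index greater than $r$ at a place $v_0$ of the real subfield $K_0$ of $E_0$. Put $Y=Y_0\otimes E$, and let $R\in U(Y)$ fix $W$ and multiply $s$ by $\theta$. If $\Gamma\subset U(Y)(K)$ contains $R$ and an arithmetic subgroup of $H=SU(Y_0)$, then it contains an arithmetic subgroup of $G=SU(Y)$.
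\end{theorem}

\begin{proof}
Fix a lattice $L_0=L_W\oplus O_{E_0}s$ and put $\Lambda=SU(L_0\otimes O_E)$. By (C), $\Gamma$ contains a principal congruence subgroup $\Delta$ of $SU(L_0)$. Put $H'=RHR^{-1}$, $\Delta'=R\Delta R^{-1}$ and $\Gamma_1=\la\Delta,\Delta'\ra\subset\Lambda\cap\Gamma$.

Regard $G$ as a $K_0$-group by restriction of scalars. Over an algebraic closure, ${\rm Lie}\,G$ is a product of $r$ copies of a simple algebra and ${\rm Lie}\,H$ is the diagonal. A proper subalgebra containing the diagonal has two equal coordinates. The conjugates $\theta_1,\dots,\theta_r$ of $\theta$ over $E_0$ are distinct, so no two coordinates agree on ${\rm Lie}\,H'$. Thus ${\rm Lie}\,H$ and ${\rm Lie}\,H'$ generate ${\rm Lie}\,G$. By Borel density, $\Gamma_1$ is Zariski dense in $G$, even as a $\Q$-group. By (W), the closure $\Lambda_1$ of $\Gamma_1$ in the congruence topology of $\Lambda$ has finite index.

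We shall find $a\in\Gamma_1s$ with
\begin{equation}\label{transitive}
\Lambda_1a=\Gamma_1a.
\end{equation}
This suffices. Indeed, $\Gamma$ then contains all $\Lambda_1$-conjugates of the reflection with eigenvalue $\theta$ along $a$. They generate an infinite group, which is normalised by $\Lambda_1$ and meets $\Lambda_1$ in a subgroup of finite index in itself. The normal subgroup theorem applies to this intersection.

\smallskip
{\it Invariants.} Fix a basis of $E$ over $E_0$, and write $x\in Y$ as $w+zs$ with $w\in W\otimes E$ and $z\in E$. The coordinates of $w$ form an $r$-tuple in $W$; let $A(x)$ be its Gram matrix. The coordinates of $x$ form an $r$-tuple in $Y_0$, with Gram matrix
\[B(x)=A(x)+Q(z),\]
where $Q(z)$ is the Gram matrix of $zs$. Put $Q'(z)=Q(\theta^{-1}z)$ and $B'(x)=A(x)+Q'(z)$. Then $B$ is invariant under $H$, and $B'$ under $H'$. We have $(x,x)=\kappa(B(x))$ for a $K_0$-linear map $\kappa$ from hermitian matrices to $K$.

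At $v_0$ use the coordinates $E\otimes_{E_0}\C=\C^r$. There $\kappa$ takes the diagonal of a matrix, and $P=Q'-Q$ has entries $(s,s)(\bar\theta_i\theta_j-1)z_i\bar z_j$. So the values of $P$ span $\ker\kappa$. Put $P(u,u')=P(u+u')-P(u)-P(u')$. There are $u_1,\dots,u_l\in E$ and $K_0$-linear maps $u'_j:\ker\kappa\to E$ such that
\begin{equation}\label{polar}
D=\sum_jP(u_j,u'_j(D))\qquad(D\in\ker\kappa).
\end{equation}

Call $x$ {\it regular} if $A(x)$, $B(x)$ and $B'(x)$ are nonsingular. The sphere $(x,x)=(s,s)$ has regular points over $v_0$: take $z=0$ and an orthogonal $r$-tuple. By Zariski density we may fix a regular $a\in\Gamma_1s$.

\smallskip
{\it Local conditions.} Let $T$ be a finite set of places of $K_0$ that omits $v_0$ and contains the other real places. Put $K_T=\prod_{v\in T}K_{0,v}$ and $Y_T=Y\otimes_{K_0}K_T$. The term {\it $T$-integral} means integral at the finite places outside $T$. Call $x\in Y$ {\it $T$-admissible} if it is regular and $T$-integral, and its $r$-tuple in $W$ is linearly independent modulo every prime of $E_0$ not above $T$.

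Fix $T_0$ so large that $a$ is $T_0$-admissible, the $u_j$ and the maps $u_j'$ are $T_0$-integral, and the following hold at all finite $v\notin T_0$. The place $v$ is odd, unramified in $E_0$ and prime to the level of $\Delta$; the lattice $L_0$ is unimodular; and the chosen basis of $E$ is an integral basis. For $T\supset T_0$, the group $\Delta$ consists of the $T$-integral points of $H$ in an open subgroup $\Omega\subset H(K_T)$ containing the real factors. Put $\Omega'=R\Omega R^{-1}$. We record three facts.

\smallskip
(i) {\it A regular point of $Y_T$ has a neighbourhood in which two vectors with the same $B$ differ by an element of $\Omega$, and two with the same $B'$ differ by an element of $\Omega'$.} The map $B$ is a submersion there, and its fibres are orbits of $H(K_T)$ by Witt's theorem. Apply the implicit function theorem, and likewise for $B'$.

(ii) {\it If $x,y$ are $T$-admissible and $y\in\Omega x$, then $y\in\Delta x$; likewise for $\Omega'$ and $\Delta'$.} Witt's theorem gives an element of $H(K_0)$ taking $x$ to $y$. At a finite $v\notin T$, both tuples span direct summands of a unimodular lattice. Witt's theorem over $O_v$ gives an integral isometry taking one to the other. Its determinant can be made $1$: the rank exceeds $2r$, so a vector of unit length is orthogonal to the tuple. The stabiliser of $x$ in $H$ is a special unitary group, which is not compact at $v_0$. Strong approximation for it corrects the rational element to one in $\Delta$.

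(iii) {\it Let $\mathcal V\subset Y_T$ be an open set of regular vectors. The set $\mathcal W$ of pairs $(A(x),z(x))$, $x\in\mathcal V$, is open. Every $T$-integral pair in $\mathcal W$ comes from a $T$-admissible vector in $\mathcal V$.} Openness holds because the Gram map is a submersion. Let $(A,z)\in\mathcal W$ be $T$-integral. At $v_0$, and over $O_v$ for finite $v\notin T$, the space $W$ contains $r$ orthogonal hyperbolic planes. So $A$ is the Gram matrix of an $r$-tuple at every place, and outside $T$ the tuple can be taken to span a direct summand. By Landherr's theorem there is a rational tuple with Gram matrix $A$. Strong approximation for $SU(W)$ away from $v_0$ moves it into the required open set.

\smallskip
{\it Step 1. Let $x$ be $T$-admissible, and let $\mathcal C\subset Y_T$ be the closure of the set of $T$-admissible vectors in $\Gamma_1x$. Then $\mathcal C$ is stable under $\Omega$ and $\Omega'$.}

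Let $y\in\Gamma_1x$ be $T$-admissible. The $h\in\Omega$ with $hy$ regular are dense. For such an $h$, take a small neighbourhood $\mathcal V$ of $hy$ as in (i). Choose a $T$-integral $z$ close to $z(hy)$. By (iii), the pair $(B(y)-Q(z),z)$ comes from a $T$-admissible $y'\in\mathcal V$. Since $B(y')=B(y)$, facts (i) and (ii) give $y'\in\Delta y$. Hence $hy\in\mathcal C$. The same argument applies to $\Omega'$.

\smallskip
{\it Step 2. A $T_0$-admissible $x$ with $(x,x)=(a,a)$, close enough to $a$ in $Y_{T_0}$, lies in $\Gamma_1a$.}

Take a neighbourhood $\mathcal V$ of $a$ as in (i), and $\mathcal W$ as in (iii). By (i)--(iii), each $T_0$-integral pair $(A,z)\in\mathcal W$ determines a $\Gamma_1$-orbit. This orbit is unchanged by a move within $\mathcal W$ that preserves $A+Q(z)$, or by one that preserves $A+Q'(z)$.

Put $z_0=z(a)$. A move of the first kind takes the pair of $x$ to $(A(a)+D,z_0)$, where $D\in\ker\kappa$ is small and $T_0$-integral. Now move $z$ along the loop
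\[z_0\to z_0+u\to z_0+u+u'\to z_0+u'\to z_0,\]
using the first and second kinds of move alternately. The change in $A$ is
\[-P(z_0)+P(z_0+u)-P(z_0+u+u')+P(z_0+u')=-P(u,u').\]
Use these loops successively with $u=\eta u_j$ and $u'=\eta^{-1}u'_j(D)$. Here $\eta\in K_0$ is a unit outside $T_0\cup\{v_0\}$ that is small at every place of $T_0$; it exists by Dirichlet's theorem. If we first fix $\eta$ small enough and then take $x$ close enough to $a$, all pairs that occur lie in $\mathcal W$. By \eqref{polar} we end at $(A(a),z_0)$.

\smallskip
{\it Step 3.} Let $\lambda\in\Lambda_1$, and choose $\gamma\in\Gamma_1$ so that $x=\gamma\lambda a$ is regular. Then $x$ is $T$-admissible for some $T\supset T_0$. The closed subgroup of $G(K_T)$ generated by $\Omega$ and $\Omega'$ contains $\Gamma_1$. It also contains the real factors of $G(K_T)$, by the computation of Lie algebras above. So it contains $\Lambda_1$. By Step 1, there are $T$-admissible vectors of $\Gamma_1x$ arbitrarily close to $a$ in $Y_T$. Those close enough are $T_0$-admissible, because $a$ is. By Step 2 they lie in $\Gamma_1a$. This proves \eqref{transitive}.
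\end{proof}

\subsection{Products}
The next lemma is a variant of the product lemma in \cite{Ve1}. It allows isomorphic factors.

\begin{lemma}\label{product}
Let $G_1,\dots,G_l$ be almost $\Q$-simple groups of real rank at least two. If $\Gamma\subset\prod G_i(\Z)$ has finite index image in each $G_i(\Z)$, then $\Gamma$ is arithmetic in its Zariski closure. A normal subgroup of $\Gamma$ with infinite image in every $G_i$ has finite index.
\end{lemma}

\begin{proof}
By induction, the image $\Gamma'$ in the first $l-1$ factors is arithmetic in a semisimple group whose $\Q$-simple factors are isogenous to some of the $G_i$. The kernel of $\Gamma\to\Gamma'$ is normal in the image of $\Gamma$ in $G_l(\Z)$. If it is infinite, it has finite index in $G_l(\Z)$, and we are done. Otherwise $\Gamma$ is, up to finite index, the graph of a homomorphism $\Gamma'\to G_l(\Z)$. By superrigidity this is virtually algebraic over $\Q$, so the graph is arithmetic. For the last assertion, take commutators with each $\Q$-simple factor and apply the normal subgroup theorem.
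\end{proof}

\section{Properties of the Gassner Representation}

We return to $E=\Q(\zeta)$. For $d=2$ the monodromy is always arithmetic by A'Campo \cite{AC}, so we assume $d\geq3$. The facts below are standard; see \cite{Ve1,DM,Mc,MN}.

Put $t_i=\zeta^{k_i}$ and $\pi_i=t_1\cdots t_i$. The space $V=V(k)$ is spanned by $\e_1,\dots,\e_{N-1}$, with the single relation $\sum(1-\pi_i)\e_i=0$. Its skew-hermitian form is linear in the first variable and is given by
\[\la\e_i,\e_i\ra=\frac{1-t_it_{i+1}}{(1-t_i)(1-t_{i+1})},\qquad
\la\e_i,\e_{i+1}\ra=\frac{-t_{i+1}}{1-t_{i+1}},\]
and $\la\e_i,\e_j\ra=0$ for $|i-j|\geq2$. The group $P_N$ acts absolutely irreducibly, and the square of the $i$-th braid generator acts by
\[R_ix=x-(1-t_i)(1-t_{i+1})\la x,\e_i\ra\e_i.\]
The images of $P_N$ and $P_{N-1}$ agree up to finitely many scalars, so we may use either as $\Gamma=\Gamma(k)$. Permuting the $k_i$, or multiplying them by a unit modulo $d$, does not affect arithmeticity.

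Let $S=\{i,\dots,j\}$ be an interval and put $\pi_S=t_i\cdots t_j$. Let $V_S$ be the $E_S$-span of $\e_i,\dots,\e_{j-1}$. The image $\Gamma_S$ of the pure braid group of $S$ is generated by maps $x\mapsto x+c\la x,u\ra u$ with $c\in E_S$ and $u\in V_S$. Its full twist acts on $V_S$ as the scalar $\pi_S$.

If $\pi_S\neq1$, then $V_S$ is nondegenerate and $\Gamma_S$ is trivial on $V_S^\perp$. On $V_S$ it acts as the monodromy of the tuple in which the complement of $S$ has been merged to one point. If $S$ is a block, then $V_S$ has a one-dimensional radical, and the quotient is the representation of the tuple $(k_i,\dots,k_j)$. The full twist is then a nontrivial transvection of $V$.

The real places of $K$ correspond to the units $\pm f$ modulo $d$. With $\mu_i=\{fk_i/d\}$, the signature at $\pm f$ is
\begin{equation}\label{signature}
\Big(\sum\mu_i-1,\ N-1-\sum\mu_i\Big).
\end{equation}
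Finally we use the following consequence of \cite{DM,Mos}.

\smallskip
(DM) Suppose that $\sum\mu_i=2$ at one place and that $V$ is definite at the others. Suppose that, whenever $i\neq j$ and $\mu_i+\mu_j<1$, the number $(1-\mu_i-\mu_j)^{-1}$ is an integer, or is a half-integer with $i,j$ in one fixed set of indices of equal weight. Then $\Gamma$ is a lattice in $PU(1,N-3)$, and hence is arithmetic.

\smallskip
If $d\in\{3,4,6\}$ and the real rank is one, these hypotheses hold for one of $f=\pm1$. The only possible half-integer comes from $\mu_i=\mu_j=1/6$.

\section{Proof of Theorem \ref{blocks}}

\subsection{The unipotent elements of a block}
Let $I=\{1,\dots,a\}$ and $J=\{a+1,\dots,N\}$ be blocks. Put
\[\xi=\sum_{i<a}(1-\pi_i)\e_i=-\sum_{j>a}(1-\pi_j)\e_j.\]
Then $\la\xi,\e_i\ra=0$ for $i\neq a$, and $\la\xi,\e_a\ra=1$. Let $M_I$ be the $E_I$-span of $\e_1,\dots,\e_{a-2}$, and $M_J$ the $E_J$-span of $\e_{a+2},\dots,\e_{N-1}$. Thus $V_I=M_I\oplus E_I\xi$ and $V_J=M_J\oplus E_J\xi$. Put
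\[c=(1-t_a)(1-t_{a+1}),\qquad\eta=c^{-1}R_a\xi=c^{-1}\xi-\e_a.\]
The vector $\eta$ is isotropic, $\la\eta,\xi\ra=1$, and
\[V=(E\xi+E\eta)\perp EM_I\perp EM_J.\]
The form takes values in $E_J$ on $Y_J=E_J\xi+E_J\eta+M_J$, and $\Gamma_J\subset U(Y_J)$.

For $v\perp\xi$ put $\tau(\xi,v)x=\la x,\xi\ra v+\la x,v\ra\xi$, and put $Z_\xi=\tau(\xi,\xi/2)$. We have
\begin{equation}\label{rules}
\begin{gathered}
\tau(\xi,v)=\tau(v,\xi),\qquad\tau(\beta\xi,v)=\tau(\xi,\bar\beta v),\\
[\tau(\xi,v),\tau(\xi,w)]=\big(\la w,v\ra+\overline{\la w,v\ra}\big)Z_\xi.
\end{gathered}
\end{equation}
The Lie algebra of $N_\xi$ consists of the maps $\tau(\xi,v)+zZ_\xi$ with $v\in EM_I\oplus EM_J$ and $z\in K$. Let $\fn_\xi$ be the set of its elements $x$ such that $\exp(lx)\in\Gamma$ for some integer $l\geq1$. This is a Lie algebra over $\Q$. Let $\fm_\xi\subset EM_I\oplus EM_J$ be the $\Q$-space of the vectors $v$ that occur in it. Define $\fn_\eta$ and $\fm_\eta$ in the same way. Since $R_a$ fixes $M_I$ and $M_J$, conjugation by it gives
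\begin{equation}\label{transfer}
\fm_\eta=\bar c\,\fm_\xi,\qquad zZ_\xi\in\fn_\xi\ \Longrightarrow\ c\bar c\,zZ_\eta\in\fn_\eta.
\end{equation}

\begin{lemma}\label{heis}
If $|J|\geq3$, then $\tau(\xi,v)\in\fn_\xi$ for all $v\in V_J$. In particular $K_JZ_\xi\subset\fn_\xi$. The same holds for $I$.
\end{lemma}

\begin{proof}
The full twist $C$ of $J\setminus\{a+1\}$ is the scalar $t_{a+1}^{-1}\neq1$ on $M_J$, and is trivial on $M_J^\perp$. So the commutator of $C$ and $R_{a+1}$ fixes $\xi$ and is trivial on $\xi^\perp/E\xi$. It therefore lies in $N_\xi$. It is not central there, for otherwise $R_{a+1}$ would commute with $C$ on $\xi^\perp$ and would preserve $EM_J$. This is false, as $R_{a+1}\e_{a+2}=\e_{a+2}+(1-t_{a+1})\e_{a+1}$.

For each $j\in J$, the full twist of $J\setminus\{j\}$ acts on $V_J/E_J\xi\simeq M_J$ as $t_j^{-1}$. So the $\Q$-algebra generated by $\Gamma_J$ on this space contains $E_J$, and the action is irreducible over $\Q$. It follows that the logarithms of $\Gamma_J\cap N_\xi$ span a space containing, for every $v\in M_J$, an element $\tau(\xi,v)+zZ_\xi$ with $z\in K_J$. Their brackets span $K_JZ_\xi$, by \eqref{rules}.
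\end{proof}

\begin{lemma}\label{finish}
Suppose that the real rank is at least two, that $|J|\geq3$, and that $EM_J\subset\fm_\xi$. If $|I|=2$ or $E_I\neq\Q$, then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
Taking brackets gives $KZ_\xi\subset\fn_\xi$. We claim that $\fm_\xi$ is a $K$-space. We may assume $K\neq\Q$. By \eqref{transfer} and (U), $\Gamma$ contains an arithmetic subgroup of $SU(E\xi+E\eta)$. So it contains the maps $\xi\mapsto u\xi$, $\eta\mapsto u^{-1}\eta$, for $u$ in a finite index subgroup of $O_K^\times$. They act on $\fm_\xi$ by multiplication by $u$. These units span $K$, since a proper subfield has smaller unit rank. This proves the claim.

If $|I|=2$, then $M_I=0$. Otherwise $M_I\subset\fm_\xi$ and $KE_I=E$. In both cases $EM_I\subset\fm_\xi$. So $\fn_\xi$ is the whole Lie algebra, and (U) applies with $g=R_a$.
\end{proof}

\subsection{Two rational structures at a cusp}

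\begin{proposition}\label{twocusps}
Suppose that $|J|\geq3$ and $K_J\neq\Q$. Suppose that either $|I|\geq3$ and $E_I\neq\Q$, or $|I|=2$ and $K_I\subset K_J$. Then $\Gamma$ is arithmetic.
\end{proposition}

\begin{proof}
The field $F=E_JK_I$ has index at most two in $E=E_JE_I$. Order $I$ so that $E=F(t_a)$.

In both cases Lemma \ref{heis} gives $K_IZ_\xi\subset\fn_\xi$. Apply \eqref{transfer} with $z=|1-t_a|^{-2}\in K_I$. We get $|1-t_{a+1}|^2Z_\eta\in\fn_\eta$, and this coefficient lies in $K_J$. So $\Gamma$ contains an element of the $K_J$-group $SU(Y_J)$ that moves $\xi$ to a vector not orthogonal to $\xi$. By Lemma \ref{heis}, it also contains an arithmetic subgroup of the unipotent radical at $\xi$ in that group. The real rank of $SU(Y_J)$ is at least $[K_J:\Q]\geq2$. By (U), $\Gamma$ contains an arithmetic subgroup of $SU(Y_J)$.

This has two consequences. First, $M_J\subset\fm_\eta$, so that $(1-\bar t_a)^{-1}M_J\subset\fm_\xi$ by \eqref{transfer}. Second, the argument with units in Lemma \ref{finish} shows that $\fm_\xi$ is a $K_J$-space. It is also a $K_I$-space. This is clear if $K_I\subset K_J$; otherwise $|I|\geq3$ and $K_I\neq\Q$, and we exchange $I$ and $J$ in the preceding argument.

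Hence $\{\beta\in E:\beta M_J\subset\fm_\xi\}$ is an $F$-space containing $1$ and $(1-\bar t_a)^{-1}$. It is therefore $E$, and Lemma \ref{finish} applies.
\end{proof}

\subsection{End of the proof}
Suppose first that there is a partition into three blocks $I_1,I_2,I_3$. Arrange them consecutively, with $I_1$ minimal. Take $I=I_1$ and $J=I_2\cup I_3$. Let $\xi'$ be the isotropic vector of the block $I'=I_1\cup I_2$. Then $\xi\in V_{I'}$ and $\xi'\in V_J$, and the two vectors span an isotropic plane. So the real rank is at least two.

For $\beta\in E_{I'}$, Lemma \ref{heis} applied to $I'$ shows that $\tau(\xi',\beta\xi)\in\fn_{\xi'}$. By \eqref{rules} this element is $\tau(\xi,\bar\beta\xi')$, so it lies in $\fn_\xi$. Since $\Gamma_J$ acts irreducibly on $V_J/E_J\xi$ over $\Q$, we get $\bar\beta M_J\subset\fm_\xi$. As $E_{I'}E_J=E$, it follows that $EM_J\subset\fm_\xi$. A minimal block with $E_I=\Q$ has two elements. So Lemma \ref{finish} applies.

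Otherwise there are complementary minimal blocks $I,J$, with $|J|\geq3$. Then $E_J\neq\Q$, and $E_I\neq\Q$ if $|I|\geq3$. If $K=\Q$, then $E_J=E$. We conclude by Lemmas \ref{heis} and \ref{finish} if the real rank is at least two, and by (DM) if it is one.

Let $K\neq\Q$, and assume that (a) does not hold. If $K_I$ or $K_J$ differs from $\Q$, then Proposition \ref{twocusps} applies, possibly with $I$ and $J$ exchanged. If both are $\Q$, then $E_I$ and $E_J$ are distinct imaginary quadratic cyclotomic fields. This is (b), up to order. \qed

\smallskip
A minimal block has at most as many elements as the group generated by its $t_i$, by the pigeonhole principle. In case (a), $E_J\neq E$, so that
\begin{equation}\label{bounds}
N\leq d/2+2\ \text{ in case (a)},\qquad N\leq4+6<d\ \text{ in case (b)}.
\end{equation}

\section{The Anisotropic Case}

In this section the $k_i$ are positive integers with sum $d$. By \eqref{signature}, $V(k)$ is definite at $f=1$, and hence anisotropic. We say that $k$ {\it refines} $k'$ if $k'$ is obtained by adding together groups of entries of $k$. Exponents denote repeated entries.

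\begin{lemma}\label{refine}
Let $k'$ be obtained by adding two entries of $k$, and suppose that both tuples define the same field $E$. Suppose that $\Gamma(k')$ is arithmetic, and that $V(k)$ has index at least two at some place. Then $\Gamma(k'')$ is arithmetic for $k''=k$ and for every refinement $k''$ of $k$ with the same sum $d$ and the same field.
\end{lemma}

\begin{proof}
Put the two entries last, and take $S=\{1,\dots,N-2\}$. Then $EV_S\simeq V(k')$ is a hyperplane of $V(k)$, on which $\Gamma_S$ acts as $\Gamma(k')$. Since $\Gamma(k)$ is irreducible, Theorem \ref{step} applies. The index does not drop on passing to a larger space, so we may repeat the argument.
\end{proof}

\subsection{Small degrees}
In each row of the following table, $k'$ satisfies (DM) at the place $f$, and $k$ is obtained by splitting one entry of $k'$.
\[\begin{array}{c|c|l|l|l|l}
d&f&k'&fk'\bmod d&k&fk\bmod d\\ \hline
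8&3&1^5,3&3^5,1&1^6,2&3^6,6\\
9&4&1^4,5&4^4,2&1^5,4&4^5,7\\
10&3&1^6,4&3^6,2&1^7,3&3^7,9\\
12&5&1^4,8&5^4,4&1^5,7&5^5,11\\
14&5&1^4,10&5^4,8&1^4,2,8&5^4,10,12\\
18&13&2^4,10&8^4,4&1^2,2^3,10&13^2,8^3,4\\
30&19&1,5^3,14&19,5^3,26&1^2,4,5^2,14&19^2,16,5^2,26
\end{array}\]
The tuple $k'$ is definite at the other places, as one checks from \eqref{signature}. For instance, when $d=30$ the values $f=1,7,13$ give $(1,5^3,14)$, $(7,5^3,8)$ and $(13,5^3,2)$. In the row $d=18$, both tuples define $\Q(e^{2\pi i/9})$. The last column always has sum $3d$ and at least six entries. So $V(k)$ has index two at $f$, and Lemma \ref{refine} applies.

For $m<d$, the group $\Gamma_{m,d}$ belongs to the tuple $(1^m,d-m)$. This equals or refines the tuple $k$ of the table as soon as
\[m\geq6,\ 5,\ 7,\ 5,\ 6,\ 8,\ 16\qquad\text{for}\qquad d=8,\ 9,\ 10,\ 12,\ 14,\ 18,\ 30\]
respectively. In the first five rows, the remaining values of $m$, other than $m=5$ for $d=14$, give finite groups or satisfy (DM) at the place $f$. The case $m=d$ has the same tuple as $m=d-1$. For $m>d$ we use Theorem \ref{blocks} and \eqref{bounds}. This proves parts [1] and [2] of Theorem \ref{burau}.

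\subsection{The degrees in $\cD$}
Part [3] of Theorem \ref{burau} follows in the same way from the next result.

\begin{proposition}\label{tower}
Let $d\in\cD$ and $17d/30-1\leq m<d$. Then $\Gamma(1^m,d-m)$ is arithmetic, and $V(1^m,d-m)$ has index at least two at some place.
\end{proposition}

\begin{proof}
The case $d=30$ was just proved. Let $d=pd_0$, where $d_0=30u\in\cD$ and $2\leq p\leq5u$, and assume the result for $d_0$. Put $m_0=17u-1$ and $E_0=\Q(\zeta^p)$. Then $2\leq[E:E_0]\leq p$. Consider
\[k=(p^{m_0},\,1,\,d-pm_0-1).\]
The space $V(k)$ has basis $\e_1,\dots,\e_{m_0}$. Take $S=\{1,\dots,m_0\}$. By induction, $\Gamma_S$ is arithmetic in the unitary group of the $E_0$-space $V_S$.

Let $W$ be the $E_0$-span of $\e_1,\dots,\e_{m_0-3}$. It belongs to the tuple $(1^M,d_0-M)$ of degree $d_0$, where $M=17u-3$. Take $f=15u-1$ if $u$ is even and $f=15u-2$ if $u$ is odd; this is a unit modulo $d_0$. By \eqref{signature}, the signature of $W$ at $f$ is $(j,M-1-j)$ with $j=\lfloor Mf/d_0\rfloor$. For $u=1$ this is $(6,7)$. For $u\geq2$ we have $M/2-17/15<Mf/d_0<M/2$, so both entries exceed $17u/2-4\geq5u+1$. In all cases the index is greater than $p$.

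Put $s=\e_{m_0-1}$, $Y_0=W\perp E_0s$ and $Y=EY_0$. The group $\Gamma_S$ contains an arithmetic subgroup of $SU(Y_0)$. The full twist of $\{m_0-1,m_0,m_0+1\}$ fixes $W$ and multiplies $s$ by $\theta=\zeta^{2p+1}$, and $E=E_0(\theta)$. The group generated by this twist and that arithmetic subgroup preserves $Y$, and acts on $Y^\perp$ through a finite group. By Theorem \ref{field}, $\Gamma(k)$ contains an arithmetic subgroup of $SU(Y)$.

Each inclusion in $Y\subset EV_S\subset V(k)$ has codimension one. The groups $\Gamma_S$ and $\Gamma(k)$ are irreducible on the two larger spaces. Two applications of Theorem \ref{step} show that $\Gamma(k)$ is arithmetic. Finally $pm_0+1\leq17d/30-1$, so $(1^m,d-m)$ refines $k$. Apply Lemma \ref{refine}.
\end{proof}

\subsection{Proof of Theorem \ref{primitive}}
Here $k$ is arbitrary again. If $N>d$, there is a block. For $N\geq5$, the inequalities \eqref{bounds} exclude both exceptions in Theorem \ref{blocks}. The only other case with $d\geq3$ is $d=3$, $N=4$, which satisfies (DM).

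Let $d\in\cD$ and $N\geq4d/5$, so that $N>d/2+2$. If there is a block, Theorem \ref{blocks} applies again. If not, $k$ is a minimal zero-sum sequence in $\Z/d\Z$ of length greater than $d/2+1$. By a theorem of Savchev and Chen \cite{SC}, such a sequence can be multiplied by a unit so that its least positive residues have sum $d$. At least $2N-d\geq3d/5$ of these residues are equal to $1$. So $k$ refines $(1^m,d-m)$ with $m=17d/30-1$. Proposition \ref{tower} and Lemma \ref{refine} finish the proof. \qed

\section{Connection with Monodromy}

We prove Theorem \ref{whole}. For $e\mid d$, $e\geq2$, let $V_e$ be the space attached to $k$ modulo $e$, with the zero entries removed. Let $G_e$ be its special unitary group (symplectic if $e=2$), regarded as a $\Q$-group. Then $H_1(X,\Q)=\bigoplus V_e$, and a finite index subgroup of $\Gamma_X$ lies in $\prod G_e(\Z)$.

Assume first the conditions on the $N_e$ in the last sentence of the theorem. Each projection is arithmetic by Theorem \ref{primitive}. If $e\notin\{2,3,4,6\}$, then $V_e$ is isotropic over a field with at least two real places. If $N_e>2e$, there are three disjoint blocks modulo $e$, and hence an isotropic plane. So every $G_e$ has real rank at least two, except possibly $G_d$ for $d\in\{2,3,4,6\}$. For $d=2,3$ there is only one factor. By Lemma \ref{product}, it remains to treat $d\in\{4,6\}$ with $G_d$ of real rank one.

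Let $e\geq2$ be a proper divisor of $d$. Partition the branch points into three sets, each with sum divisible by $e$ and each containing a branch point of the quotient of degree $e$. The three sums are not all divisible by $d$, since $V_d$ has no isotropic plane. Take a set whose sum is not divisible by $d$. The twist around it has finite order on $V_d$ and infinite order on $V_e$. So the kernel of $\Gamma_X\to U(V_d)$ has infinite image in every other factor. By Lemma \ref{product}, it has finite index in the projection of $\Gamma_X$ to the other factors, and that projection is arithmetic. Hence $\Gamma_X$ is arithmetic.

Now let all $k_i$ be prime to $d$, so that $N_e\geq n+1$ for every $e$. In case [1], the conditions just treated are satisfied. In cases [2] and [3], they are satisfied by the proper divisors of $d$, since $n+1>\max(d/2,12)$. The primitive part is arithmetic by Theorem \ref{primitive} or Theorem \ref{burau}. It has real rank at least two, being either isotropic or covered by Proposition \ref{tower} and refinement. Lemma \ref{product} completes the proof. \qed

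\begin{thebibliography}{PrR}

\bibitem[AC]{AC} N. A'Campo, Tresses, monodromie et le groupe symplectique, Comment. Math. Helv. {\bf 54} (1979), 318--327.

\bibitem[BP]{BP} A. Borel and G. Prasad, Values of isotropic quadratic forms at $S$-integral points, Compositio Math. {\bf 83} (1992), 347--372.

\bibitem[CV]{CV} I. Chatterji and T. N. Venkataramana, Discrete linear groups containing arithmetic groups, arXiv:0905.1813.

\bibitem[DM]{DM} P. Deligne and G. D. Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IHES {\bf 63} (1986), 5--89.

\bibitem[Kn]{Kn} M. Kneser, Normalteiler ganzzahliger Spingruppen, J. Reine Angew. Math. {\bf 311/312} (1979), 191--214.

\bibitem[Mar]{Mar} G. A. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.

\bibitem[Mc]{Mc} C. McMullen, Braid groups and Hodge theory, Math. Ann. {\bf 355} (2013), 893--946.

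\bibitem[MN]{MN} G. Menet and D.-M. Nguyen, Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity, arXiv:2310.10401.

\bibitem[Mos]{Mos} G. D. Mostow, Generalized Picard lattices arising from half-integral conditions, Publ. Math. IHES {\bf 63} (1986), 91--106.

\bibitem[No]{No} M. V. Nori, On subgroups of $GL_n(\mathbb F_p)$, Invent. Math. {\bf 88} (1987), 257--275.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.

\bibitem[PrR]{PrR} G. Prasad and A. Rapinchuk, Computation of the metaplectic kernel, Publ. Math. IHES {\bf 84} (1996), 91--187. See also their survey, arXiv:0809.1622.

\bibitem[Ra]{Ra} M. S. Raghunathan, A note on generators for arithmetic subgroups of algebraic groups, Pacific J. Math. {\bf 152} (1992), 365--373.

\bibitem[Rat]{Rat} M. Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, Duke Math. J. {\bf 63} (1991), 235--280.

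\bibitem[SC]{SC} S. Savchev and F. Chen, Long zero-free sequences in finite cyclic groups, Discrete Math. {\bf 307} (2007), 2671--2679.

\bibitem[Va]{Va} L. N. Vaserstein, On the group $SL_2$ over Dedekind rings of arithmetic type, Math. USSR Sb. {\bf 18} (1972), 321--332; The structure of classical arithmetic groups of rank greater than one, ibid. {\bf 20} (1973), 465--492.

\bibitem[Ve1]{Ve1} T. N. Venkataramana, Monodromy of cyclic coverings of the projective line, Invent. Math. {\bf 197} (2014), 1--45; arXiv:1204.4778.

\bibitem[Ve2]{Ve2} T. N. Venkataramana, Image of the Burau representation at $d$-th roots of unity, Ann. of Math. {\bf 179} (2014), 1041--1083.

\bibitem[Ve3]{Ve3} T. N. Venkataramana, On systems of generators of arithmetic subgroups of higher rank groups, Pacific J. Math. {\bf 166} (1994), 193--212.

\bibitem[We]{We} B. Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups, Ann. of Math. {\bf 120} (1984), 271--315.

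\end{thebibliography}
\end{document}
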